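# The corona theorem fails in the ball and in the polydisc

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D\subset\mathbb C^n$, $n\ge2$, be the polydisc or a bounded domain with $C^2$ boundary, such as the ball. We prove that $H^\infty(Y)$ is a retract of the algebra $H^\infty(D)$ for every simply connected domain $Y$, of any dimension. It follows that the corona theorem fails on $D$, already for two functions, and that $H^\infty(D)$ has infinite Bass and topological stable rank.

## 1. Introduction

A tuple $(f_1,\dots,f_m)$ in a commutative unital Banach algebra is *unimodular* if the Bézout equation $\sum f_jg_j=1$ is solvable. The *Bass stable rank* is the least $m$ such that every unimodular $(f_1,\dots,f_m,f)$ reduces to a unimodular tuple $(f_j+a_jf)_{j\le m}$. The *topological stable rank*, which is at least as large, is the least $m$ for which the unimodular $m$-tuples are dense.

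Mortini and Rupp [12] proved that both ranks are infinite for the algebra of analytic almost periodic functions, by finding function theory in arbitrarily many variables inside it. Mortini [11] constructed subalgebras of the disc algebra with prescribed stable rank. We show that function theory in arbitrarily many variables also occurs in the full algebra $H^\infty$ of the two-dimensional ball and of the bidisc, and does so as a retract. This decides the *corona problem* for these domains: is every tuple of bounded holomorphic functions with $\inf\sum|f_j|>0$ unimodular?

**Previous results.**

- In the disc $\mathbb D$ the answer is yes (Carleson [5]). The Bass stable rank of $H^\infty(\mathbb D)$ is $1$ (Treil [16]), and its maximal ideal space has covering dimension $2$ (Suárez [15]).
- Cole found a counterexample on a Riemann surface [8]. Sibony [14] and Fornæss–Sibony [7] found counterexamples on special smooth pseudoconvex domains with weakly pseudoconvex points.
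- In the ball and in strictly pseudoconvex domains there are solutions in BMOA and in $H^p$, $p<\infty$ [17, 1, 2]. There are $H^p$ solutions in the polydisc [10]. The corona theorem holds for the multipliers of the Drury–Arveson space [6].

The $H^\infty$ problem in the ball and polydisc has remained open; see Xing [18] for the state of the subject in November 2026. Affirmative solutions are claimed in the preprints [9, 13], and our result contradicts them. The proof of [13, Theorem 2.4] treats only the maximal ideals given by points of the domain. We do not analyse [9].

**Theorem A.** *Let $n\ge2$, and let $D\subset\mathbb C^n$ be either*

*(i) a domain that lies in a ball and touches its boundary sphere at a point near which $\partial D$ is $C^2$, or*

*(ii) the polydisc $\mathbb D^n$.*

*For every $N$ and every simply connected domain $Y\subset\mathbb C^N$ there are a holomorphic map $F:D\to Y$ and a contractive unital algebra homomorphism $\Pi:H^\infty(D)\to H^\infty(Y)$ such that*
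$$\Pi(g\circ F)=g\qquad\text{for all }g\in H^\infty(Y).$$

Every bounded domain with $C^2$ boundary satisfies (i): take a boundary point farthest from the origin. In particular, (i) covers the ball and all strictly pseudoconvex domains.

**Corollary B.** *Let $D$ be as in Theorem A.*

1. *For every $0<\delta<1$ there are $f_1,f_2\in H^\infty(D)$ with $\delta<|f_1|^2+|f_2|^2<1$ on $D$ for which $f_1g_1+f_2g_2=1$ has no solution in $H^\infty(D)$.*
2. *The Bass and topological stable ranks of $H^\infty(D)$ are infinite.*
3. *The maximal ideal space of $H^\infty(D)$ has infinite covering dimension.*
4. *Some unimodular triple over $H^\infty(D)$ is not the first row of an invertible matrix.*

*Moreover, the Banach spaces $H^\infty(\mathbb D^n)$, $n\ge2$, are all isomorphic.*

By contrast, Bourgain [3] proved that the polydisc algebras $A(\mathbb D^n)$ are pairwise non-isomorphic.

**Method.** We construct $F$ so that $D$ contains many approximate lifts of a given finite family of analytic discs in $Y$. Each bounded holomorphic function on $D$ will, on at least one of the lifts, nearly respect the intersections of the discs. In the limit it defines a function on $Y$.

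The intersection points $c\in Y$ are treated one at a time. We first make $F$ equal to $c$ on a connected complex curve (Lemmas 1 and 2); this has no analogue in one variable. We then place a finite tree of copies of $F$ along the curve and its copies (Lemma 3). If a function is far from constant on one copy of the curve, its modulus is larger by a fixed amount on some copy of the next generation. For a bounded function this must stop.

The argument uses several classical ideas: dominating sequences [4], Poincaré series, and peak functions composed with thin conformal maps. Transferring the Bézout equation to a space where it is obstructed is in the spirit of the examples of Cole and Sibony. The induction resembles the partite construction of Nešetřil and Rödl in Ramsey theory. The proofs rely only on textbook results.

## 2. Notation

In Sections 2–5, $\Omega$ is the unit ball $\mathbb B\subset\mathbb C^2$ or the bidisc $\mathbb D^2$. The domain $Y\subset\mathbb C^N$ is **simply connected if $\Omega=\mathbb B$, and convex if $\Omega=\mathbb D^2$.**

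Norms are Euclidean. We write $A(D,Y)$ for the continuous maps $\overline D\to Y$ that are holomorphic in $D$, and $A(D)=A(D,\mathbb C)$. Let $\mathcal H$ be the class of holomorphic maps $h$ from $\Omega$ to a Euclidean space of any finite dimension with $|h|\le1$.

**Coordinates.** Let $\mathbb H$ be the right half-plane, with hyperbolic distance $d$ of curvature $-1$. Besides the usual coordinates $z$ on $\Omega$ we use coordinates $w$, in which we define maps $\iota$, $\operatorname{pr}$ and automorphisms $T_a$ for $a=r+it\in\mathbb H$.

- *Ball.* Put $w=\big(\frac{1+z_1}{1-z_1},\frac{z_2}{1-z_1}\big)$, so that $\Omega=\{\operatorname{Re}w_1>|w_2|^2\}$. Set
$$\iota(a)=(a,0),\qquad \operatorname{pr}w=w_1,\qquad T_aw=(rw_1+it,\sqrt r\,w_2).$$
- *Bidisc.* Put $w_k=\frac{1+z_k}{1-z_k}$, so that $\Omega=\mathbb H^2$. Set
$$\iota(a)=(a,a),\qquad \operatorname{pr}w=w_1+|w_1-w_2|,\qquad T_aw=(rw_1+it,rw_2+it).$$

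Points of $\overline\Omega$ where $w$ is undefined are *at infinity*. Let $o=\iota(1)$ be the point $z=0$. In both cases $T_ao=\iota(a)$ and $\operatorname{pr}\circ T_a=r\operatorname{pr}+it$. All automorphisms of $\Omega$ are holomorphic near $\overline\Omega$.

A map $f\in A(\Omega,\mathbb C^N)$ *decays* if
$$|f(z)|\le Ce^{-2d(1,\operatorname{pr}z)}\qquad(z\in\overline\Omega).$$
Here the distance is $\infty$ if $z$ is at infinity or $\operatorname{pr}z\in i\mathbb R$. It suffices that $|f|\le C\kappa(\operatorname{pr}z)^2$ on $\Omega$, where
$$\kappa(a)=\frac{\operatorname{Re}a}{|1+a|^2}=\frac1{4\cosh^2(d(1,a)/2)}\le e^{-d(1,a)}.$$

**Slices and measures.** A *slice* is an image of $\Delta=\iota(\mathbb H)$ under an automorphism. The slices of the ball are its nonempty intersections with complex affine lines. The slices of the bidisc are the graphs of automorphisms of $\mathbb D$. The boundary circles of two distinct slices meet in a finite set.

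Let $d\omega=dt/(\pi(1+t^2))$. If $u$ is an automorphism with $u(o)=x$, the image of $\omega$ under $t\mapsto u\iota(it)$ is a *circle measure at $x$*, belonging to the slice $u\Delta$. It represents evaluation at $x$ on $A(\Omega)$. Every slice has such a measure at each of its points.

A *test measure* $\lambda$ is the sum of a finite positive measure on the open set $\Omega$ and finitely many circle measures. Test measures have no mass at infinity, and automorphisms preserve their class. Write $\|f\|_\lambda=\int|f|\,d\lambda$. We use the following fact.

$(*)$ If $\theta_n\in A(\Omega)$, $|\theta_n|\le1$, and $\theta_n\to1$ at one point of $\Omega$, then $\theta_n\to1$ in $\lambda$-measure for every test measure $\lambda$.

Indeed, the convergence is locally uniform by Montel's theorem and the maximum principle. Also $\int|1-\theta_n|^2d\nu\le2-2\operatorname{Re}\theta_n(x)$ for a circle measure $\nu$ at $x$.

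**Cutoffs.** A *cutoff* is a function $\psi\in A(\mathbb D)$ with $|\psi|\le1$, $\psi(0)=0$ and $\psi(1)=1$. Riemann maps onto thin ellipses give cutoffs whose range lies in any prescribed neighbourhood of $[0,1]$. We call these *thin*.

## 3. Three lemmas

The first lemma replaces approximate constancy on given slices by exact constancy on new slices.

**Lemma 1.** *Let $0<\varepsilon<1$ and $C_\varepsilon=e^{640/\varepsilon}$. Suppose that $Y$ contains the closed ball of radius $2C_\varepsilon\delta$ about $c$. Let $F\in A(\Omega,Y)$, and let $\nu_1,\dots,\nu_m$ be circle measures at $x_1,\dots,x_m$, belonging to distinct slices, with*
$$\int|F-c|\,d\nu_j<\varepsilon\delta .$$
*Let $\lambda$ be a test measure with no mass on the boundaries of these slices.*

*Then there are $F'\in A(\Omega,Y)$ with $\|F'-F\|_\lambda$ as small as we wish, a finite union $V$ of slices on which $F'=c$, and a finite set $P\subset V$ such that*
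$$\operatorname{dist}\big(h(x_j),\operatorname{conv}h(P)\big)\le4\varepsilon\qquad(h\in\mathcal H,\ 1\le j\le m).\tag{1}$$

*Proof.* We first make a construction for each $j$, in coordinates where the automorphism defining $\nu_j$ is the identity.

By Chebyshev's inequality there is a finite union $E\subset\mathbb R$ of nondegenerate compact intervals such that $\omega(E)>1-\varepsilon$ and $|F-c|<\delta$ on $K_j=\iota(iE)$. Since the slices are distinct, we can make $K_1,\dots,K_m$ disjoint. For small $r>0$ put
$$J=E\cap\varepsilon r\mathbb Z,\qquad P_j=\{\iota(r+it):t\in J\}.$$
Then $\#J=O(1/r)$. All limits below are as $r\to0$.

If $h\in\mathcal H$ and $g=h\circ\iota$, then $|g'(a)|\le1/\operatorname{Re}a$. So $g(1)$ is within $r$ of
$$g(1+r)=\int g(r+it)\,d\omega(t).$$
In the integrand, replace each $t\in E$ by a point of $J$ within distance $\varepsilon r$, and each $t\notin E$ by a fixed point of $J$. The error is at most $\varepsilon+2\varepsilon$. This proves (1) for $P=\bigcup P_j$ and small $r$.

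For $t\in J$ define
$$s_t=\frac{w_1-it}{r}\quad\text{(ball)},\qquad s_t=\frac{\sqrt{w_1-it}\,\sqrt{w_2-it}}{r}\quad\text{(bidisc)},$$
with principal roots. Then $\operatorname{Re}s_t\ge0$, and $\{s_t=1\}$ is a slice through $\iota(r+it)$. The function
$$B_j=\prod_{t\in J}\Big(1-\Big(\frac2{1+s_t}\Big)^6\Big)$$
vanishes on all these slices. Since $|1+s_t|\ge\max(1,|s_t|)$,
$$\sum_{t\in J}|1+s_t|^{-6}\le2\sup_{y\in\mathbb R}\sum_{t\in\varepsilon r\mathbb Z}\min\Big(1,\frac{r^2}{(y-t)^2}\Big)\le2\Big(1+\frac4\varepsilon\Big)\le\frac{10}\varepsilon .$$
Hence $|B_j|\le C_\varepsilon$.

In the ball put $Z_j=\emptyset$ and $\theta_j=1$. In the bidisc put
$$Z_j=\bigcup_{k=1,2}\ \bigcup_{t\in J}\{|w_k-it|<r^{3/2}\},\qquad \theta_j=\prod_{k=1,2}\ \prod_{t\in J}\frac{w_k-it}{w_k-it+r^{5/4}} .$$
Then $\theta_j\in A(\Omega)$, $|\theta_j|\le1$, $\theta_j(x_j)\to1$, and $|\theta_j|\le r^{1/4}$ on $Z_j$. The function $B_j$ is continuous on $\overline\Omega$, except at the bidisc points $(it,\infty)$ and $(\infty,it)$, $t\in J$. At those points $\theta_j=0$.

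Let $U$ be any neighbourhood of $K_j$ in $\overline\Omega$. Off $U$, the quantity $|w_1-it|$ in the ball, or $\max_k|w_k-it|$ in the bidisc, is bounded below uniformly for $t\in E$. Thus $|s_t|^2\ge c_Ur^{-1/2}$ off $U\cup Z_j$, with $c_U>0$. Therefore
$$B_j=1+O(r^{1/2})\quad\text{uniformly off }U\cup Z_j.\tag{2}$$

Now let $B=\prod B_j$, $\theta=\prod\theta_j$ and $Z=\bigcup Z_j$, and put
$$F'=c+(F-c)\,\psi(\theta)\,B.$$
Here $\psi$ is a fixed cutoff, so thin that $c+(F-c)\psi(\theta)$ stays in a compact set $L\subset Y$ independent of $r$. In the bidisc this is possible by convexity, and in the ball $\psi(\theta)=1$.

The map $F'$ is continuous on $\overline\Omega$ and equals $c$ on the union $V$ of all the slices $\{s_t=1\}$. To check its range, take disjoint neighbourhoods $U_j$ of $K_j$ on which $|F-c|<\delta$.

- On $Z$, $F'\to c$ uniformly.
- On $U_j\setminus Z$, (2) for the other factors gives $|F'-c|\le(1+o(1))C_\varepsilon\delta$.
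- Elsewhere, $\operatorname{dist}(F',L)\to0$ uniformly.

So $F'\in A(\Omega,Y)$ for small $r$.

Finally, $\theta\to1$ in $\lambda$-measure by $(*)$, and hence $\lambda(Z)\to0$. Since $\lambda(K_j)=0$, (2) shows that $B\to1$ in $\lambda$-measure. All the functions are uniformly bounded, so $\|F'-F\|_\lambda\to0$. ∎

The second lemma connects the slices.

**Lemma 2.** *Let $F\in A(\Omega,Y)$ equal $c$ on a nonempty finite union $V$ of slices, and let $\lambda$ be a test measure. There are $F'\in A(\Omega,Y)$ with $\|F'-F\|_\lambda$ as small as we wish, a connected finite union $V'\supset V$ of slices on which $F'=c$, and an automorphism $u$ such that $u\Delta\subset V'$ and $F'\circ u-c$ decays.*

*Proof for the ball.* A *real circle* is a set $\{e\cos t+e'\sin t:t\in\mathbb R\}$, where $e,e'$ is an orthonormal basis of $\mathbb C^2$. It meets each complex affine line in at most two points.

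Two unit vectors with real inner product lie on a real circle. Given any two unit vectors, some third unit vector has real inner product with both, since this imposes only two real linear conditions. So there is a connected finite union $\Gamma$ of real circles meeting the boundary of each slice of $V$. The set $\Gamma\cap\overline V$ is finite.

The polynomial $\frac12(1+\langle z,e\rangle^2+\langle z,e'\rangle^2)$ peaks on the corresponding real circle: it equals $1$ there and has modulus less than $1$ elsewhere in $\overline{\mathbb B}$. If $g_1,\dots,g_l$ are these polynomials for the circles of $\Gamma$, then
$$g=\exp\Big(-\prod_j(1-g_j)^{1/l}\Big)\in A(\mathbb B)$$
peaks on $\Gamma$.

Holomorphic polynomials are dense in $C(\Gamma)$. Indeed, suppose a measure on $\Gamma$ annihilates them. Multiplying by $g_j^n$ and letting $n\to\infty$ shows that its restriction to each circle does too. That restriction is zero by the Weierstrass theorem, because $\langle z,e\rangle$ and $\langle z,e'\rangle$ are real on the circle.

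Since $\Gamma$ is a finite graph and $Y$ is simply connected, there is a homotopy $H:\Gamma\times[0,1]\to Y$ from $F|_\Gamma$ to the constant $c$, fixed on $\Gamma\cap\overline V$. Choose $\delta>0$ so that the closed $\delta$-neighbourhood of its range lies in $Y$.

Let $p$ be the product of affine functions defining the slices of $V$. The map $H(z,s)-F(z)$ vanishes wherever $sp(z)=0$, so it is a uniform limit of continuous multiples of $sp(z)$. By the density just proved, there is a polynomial map $Q(z,s)$ for which
$$\Phi(z,s)=F(z)+s\,p(z)Q(z,s)$$
satisfies $|\Phi-H|<\delta$ on $\Gamma\times[0,1]$.

The map $\Phi$ sends a neighbourhood of $(\overline{\mathbb B}\times\{0\})\cup(\Gamma\times[0,1])$ in $\overline{\mathbb B}\times\mathbb C$ into $Y$. Hence, for a thin cutoff $\psi$ and all large $n$,
$$F_1(z)=\Phi\big(z,\psi(g(z)^n)\big)$$
belongs to $A(\mathbb B,Y)$. It equals $c$ on $V$, and $|F_1-c|<\delta$ on $\Gamma$. As $n\to\infty$ it converges boundedly to $F$ off the $\lambda$-null set $\Gamma$. Fix $n$ large.

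For small $\tau>0$ choose a set $S\subset\Gamma$ of $O(1/\tau)$ points, with gaps of angle at most $\tau$ on each circle. Include in $S$ the set $\Gamma\cap\overline V$ and all intersection points of the circles. Put $\rho=\cos\tau$, and let $V'$ be the union of $V$ and the slices
$$L_\zeta=\{z\in\mathbb B:\langle z,\zeta\rangle=\rho\},\qquad\zeta\in S.$$

If $\zeta,\zeta'$ are neighbours at angle $t\le\tau$, then $L_\zeta$ and $L_{\zeta'}$ both contain $\rho(\zeta+\zeta')/(1+\cos t)$, whose norm is $\rho/\cos(t/2)<1$. If $\zeta$ lies on the boundary of a slice of $V$ with Euclidean centre $a$, then $\langle z,\zeta\rangle$ takes every value in $[|a|^2,1)$ on the segment $[a,\zeta)$. So $L_\zeta$ meets that slice for small $\tau$. Thus $V'$ is connected.

Let
$$B(z)=\prod_{\zeta\in S}\frac{\rho-\langle z,\zeta\rangle}{1-\rho\langle z,\zeta\rangle},\qquad F'=c+(F_1-c)B^4 .$$
We have $|B|\le1$. Off any neighbourhood of $\Gamma$ each factor is $1+O(\tau^2)$, so $B\to1$ uniformly there as $\tau\to0$. On a fixed neighbourhood of $\Gamma$ we have $|F'-c|\le|F_1-c|<\delta$. Hence $F'\in A(\mathbb B,Y)$ for small $\tau$, and $\|F'-F_1\|_\lambda\to0$. Clearly $F'=c$ on $V'$.

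Choose $u$ mapping $\Delta=\{z_2=0\}$ onto some $L_\zeta$. Then $B\circ u$ is holomorphic near $\overline{\mathbb B}$ and vanishes on $\Delta$. Therefore
$$|F'\circ u-c|\le C|z_2|^4\le C(1-|z_1|^2)^2=16C\kappa(w_1)^2 .$$

*Proof for the bidisc.* Let $p$ be a nonzero constant times a finite product of factors $\xi-z_k$ with $|\xi|=1$. Let $\theta$ be the corresponding product of the factors $(\xi-z_k)/((1+\tau)\xi-z_k)$. Then $|\theta|\le1$, and $\theta(o)\to1$ as $\tau\downarrow0$. For any cutoff $\psi$ we have $\psi(\theta)=pg$ with $g\in A(\mathbb D^2)$. Convexity of $Y$ and $(*)$ now give:

$(**)$ Any $G\in A(\mathbb D^2,Y)$ can be approximated, in the norm of any test measure, by maps $c+(G-c)pg\in A(\mathbb D^2,Y)$ with $g\in A(\mathbb D^2)$.

Let the slices of $V$ be the graphs of $m_1,\dots,m_l\in\operatorname{Aut}\mathbb D$. For $0<\rho<1$, let $a_j$ be the hyperbolic midpoint of $0$ and $m_j^{-1}(\rho)$. The distance from $0$ to $a_j$ equals the distance from $\rho$ to $m_j(a_j)$. So some slice contains both $(0,\rho)$ and $(a_j,m_j(a_j))$. It is the zero set of
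$$p_{j,\rho}=z_2(1+\rho\xi_jz_1)-(\rho+\xi_jz_1),\qquad|\xi_j|=1.$$

Along a sequence $\rho\to1$, each $\xi_j$ converges to some $\xi_j^*$. Then
$$p_\rho:=\prod_jp_{j,\rho}^2\ \longrightarrow\ p:=\prod_j(z_2-1)^2(1+\xi_j^*z_1)^2$$
uniformly on the closed bidisc. Apply $(**)$ to $F$ and this $p$, and then take $\rho$ close to $1$. We obtain
$$F_1=c+(F-c)p_\rho g\in A(\mathbb D^2,Y)$$
with $\|F_1-F\|_\lambda$ small. It equals $c$ on the union $V'$ of $V$ and the new slices, and $V'$ is connected.

Let $u$ map the diagonal $\Delta$ onto a new slice. Then $|F_1\circ u-c|\le C|z_1-z_2|^2$. Apply $(**)$ to $F_1\circ u$, with the polynomial $(1-z_1)^2(1-z_2)^2$ and the measure $(u^{-1})_*\lambda$, and call the result $F'\circ u$. Then $F'=c$ on $V'$, and $|F'\circ u-c|$ is at most a constant times the square of
$$|z_1-z_2||1-z_1||1-z_2|=\frac{8|w_1-w_2|}{|1+w_1|^2|1+w_2|^2}\le72\,\kappa(\operatorname{pr}w).$$
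The last inequality holds because $|1+w_k|\ge1$, $\operatorname{Re}\operatorname{pr}w\ge|w_1-w_2|$, and $|1+\operatorname{pr}w|\le3\max_k|1+w_k|$. ∎

The third lemma is the main step.

**Lemma 3.** *Let $F\in A(\Omega,Y)$ equal $c$ on a connected finite union $V\supset\Delta$ of slices, and suppose that $f=F-c$ decays. Let $P\subset V$ be finite, let $\lambda$ be a test measure, and let $\varepsilon,\eta>0$. There are $\widetilde F\in A(\Omega,Y)$ and a finite family $\mathcal G$ of automorphisms such that:*

*(a) $\|\widetilde F\circ\gamma-F\|_\lambda<\eta$ for every $\gamma\in\mathcal G$;*

*(b) for every $h\in\mathcal H$ there is $\gamma\in\mathcal G$ with $|h(\gamma p)-h(\gamma o)|\le\varepsilon$ for all $p\in P$.*

*Proof.* **Step 1: a uniform maximum principle.** There are a nonempty finite set $Q\subset V$ and $\beta\in(0,1)$ such that, for all $h\in\mathcal H$,
$$\max_P|h-h(o)|>\varepsilon\quad\Longrightarrow\quad\max_Q|h|>|h(o)|+\beta.\tag{3}$$

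By projecting onto the span of $h(o)$ and $h(p)$, it suffices to prove this for maps into $\mathbb C^2$. Suppose it fails. Let $Q$ increase to a dense subset of $V$ and let $\beta\to0$. Montel's theorem gives $h$ with $|h|\le|h(o)|$ on $V$ and $\max_P|h-h(o)|\ge\varepsilon$.

A holomorphic map from a disc to Euclidean space is constant if its norm attains its maximum. So $h=h(o)$ on $\Delta$, then on each slice of $V$ meeting $\Delta$, and so on. Since $V$ is connected, $h$ is constant on $V$, a contradiction.

**Step 2: copies along a slice.** Let $E\subset\mathbb R$ be compact with $\omega(E)>1-\beta/4$, and put $K=\iota(iE)$. For $R\ge1$, let $\Lambda_R$ be a maximal subset of
$$\{r+it:0<r\le1/R,\ t\in E\}$$
whose points are at mutual hyperbolic distance at least $R$.

A hyperbolic disc of radius $s$ contains $O(e^s)$ points of $\Lambda_R$, uniformly in $R$, by comparison of areas. Decay gives $|f(T_a^{-1}z)|\le Ce^{-2d(a,\operatorname{pr}z)}$. Hence
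$$\sum_{a\in\Lambda_R,\ d(a,\operatorname{pr}z)\ge s}|f(T_a^{-1}z)|\le C'e^{-s}\qquad(s\ge0),\tag{4}$$
with $C'$ independent of $R$ and $z$. All terms vanish if $z$ is at infinity or $\operatorname{pr}z\in i\mathbb R$.

Put $S_R=\sum_{a\in\Lambda_R}|f\circ T_a^{-1}|$, so that $S_R\le C'$. The following hold as $R\to\infty$.

(i) At each point, the terms of $S_R$ other than the largest sum to at most $C'e^{-R/2}$. Indeed, at most one $a$ has $d(a,\operatorname{pr}z)<R/2$.

(ii) $S_R\to0$ uniformly off each neighbourhood of $K$. Indeed, there $\operatorname{pr}z$ stays at a positive Euclidean distance from $iE$, so $d(\Lambda_R,\operatorname{pr}z)\to\infty$ uniformly. Since $S_R=0$ on $K$, it follows that $S_R\to0$ at every point of $\overline\Omega$.

(iii) For each $z$ not at infinity, uniformly in $a\in\Lambda_R$,
$$\operatorname{dist}(T_az,K)\to0,\qquad\sum_{a'\ne a}|f(T_{a'}^{-1}T_az)|\to0.$$
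The first limit follows from the formula for $T_a$. The second follows from (4), because $d(a',\operatorname{pr}T_az)\ge R-d(1,\operatorname{pr}z)$.

For each fixed $R$ there is also a finite set $\Lambda_R'\subset\Lambda_R$ with
$$|h(o)|\le\max_{a\in\Lambda_R'}|h(T_ao)|+\beta/2\qquad(h\in\mathcal H).\tag{5}$$
It suffices to prove this for scalar $h$. By maximality, every point of $iE$ is a nontangential limit of points of $\Lambda_R$. Fatou's theorem and the Poisson formula for $h\circ\iota$ therefore give
$$|h(o)|\le\sup_{a\in\Lambda_R}|h(\iota(a))|+\beta/4.$$
If (5) failed for every finite subset, a normal limit would contradict this inequality.

**Step 3: the tree.** Decrease $\eta$ so that the $\eta$-neighbourhood of $F(\overline\Omega)$ lies in $Y$. For each $x\in Q$ choose a circle measure $\nu_x$ at $x$ belonging to a slice of $V$, defined by an automorphism $u_x$. Add these measures to $\lambda$, and let $L\ge1$ be the resulting total mass. Fix an integer $G\ge2/\beta$ and put
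$$\eta_k=\eta\Big(\frac\beta{4L}\Big)^{G-k},\qquad0\le k\le G.$$

We build an indexed family $\mathcal G$ with generations $0,\dots,G$. Generation $0$ consists of the identity. We maintain two conditions on the current family.

(I) At each point of $\overline\Omega$, the terms of $\sigma=\sum_{\gamma}|f\circ\gamma^{-1}|$ other than the largest sum to less than $\eta$.

(II) If $\gamma$ has generation $k$, then $\sum_{\gamma'\ne\gamma}\|f\circ\gamma'^{-1}\circ\gamma\|_\lambda<\eta_k$.

For each $\gamma$ of generation $k<G$ and each $x\in Q$, in turn, we add finitely many members of generation $k+1$ as follows.

Put $u=\gamma u_x$. Since $f=0$ on the support of $\nu_x$, condition (II) gives $\int\sigma(u\iota(it))\,d\omega(t)<\eta_k$. By Chebyshev's inequality there is a compact $E$ with $\omega(E)>1-\beta/4$ and
$$\max_K\sigma\circ u<\eta_{k+1}/L,\qquad K=\iota(iE).\tag{6}$$
Add the automorphisms $uT_a$, $a\in\Lambda_R'$. We check that both conditions persist for large $R$; here $\sigma$ denotes the old sum.

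For (I), by (6) there is a neighbourhood $U$ of $uK$ with $\sup_U\sigma<\eta$. On $U$, condition (I) follows from (i). Off $U$ it follows from (ii), since by compactness the old inequality (I) holds with a uniform margin.

For (II), the sum belonging to an old member $\gamma_1$ increases by at most $\int S_R\circ u^{-1}\circ\gamma_1\,d\lambda$. This tends to $0$ by (ii) and bounded convergence. For a new member $uT_a$, the sum is at most
$$\int\Big(\sigma(uT_az)+\sum_{a'\ne a}|f(T_{a'}^{-1}T_az)|\Big)\,d\lambda(z).$$
The integrands are uniformly bounded, and $\lambda$ has no mass at infinity. By (iii) and Fatou's lemma, the supremum over $a$ of this integral has upper limit at most $L\max_K\sigma\circ u$. By (6), this is less than $\eta_{k+1}$.

The construction ends after finitely many additions.

**Step 4: conclusion.** Put
$$\widetilde F=c+\sum_{\gamma\in\mathcal G}f\circ\gamma^{-1}.$$
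By (I), each value of $\widetilde F$ is within $\eta$ of a value of $F$, so $\widetilde F\in A(\Omega,Y)$. Condition (II) gives (a).

Suppose that (b) fails for some $h$, and let $\gamma$ have generation $k<G$. By (3) applied to $h\circ\gamma$, there is $x\in Q$ with $|h(\gamma x)|>|h(\gamma o)|+\beta$. By (5) applied to $h\circ\gamma u_x$, some $\gamma'$ of generation $k+1$ satisfies
$$|h(\gamma'o)|>|h(\gamma o)|+\beta/2.$$
After $G$ steps we reach a point where $|h|>1$, a contradiction. ∎

## 4. Lifting finite configurations of discs

**Proposition 4.** *Let $X$ be a disjoint union of finitely many copies of $\overline{\mathbb D}$, and let $\varphi:X\to Y$ be continuous and holomorphic in the interior. Let $M$ be a finite set of interior points, lying on the real diameters if $\Omega=\mathbb D^2$. Let $0<\varepsilon<1$.*

*There are $F\in A(\Omega,Y)$ and a finite family $\mathcal A$ of continuous maps $X\to\Omega$, holomorphic in the interior, such that:*

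*(a) $|F\circ\alpha-\varphi|<\varepsilon$ on $X$ for every $\alpha\in\mathcal A$;*

*(b) for every $h\in\mathcal H$ there is one $\alpha\in\mathcal A$ such that*
$$|h(\alpha p)-h(\alpha q)|\le10\varepsilon\quad\text{for all }p,q\in M\text{ with }\varphi(p)=\varphi(q).$$

*Proof.* Write $\varphi(M)=\{c_1,\dots,c_m\}$. Choose $\delta>0$ so that $Y$ contains the closed ball of radius $2C_\varepsilon\delta$ about each $c_v$. By induction on $v=0,\dots,m$ we find $F$ and $\mathcal A$ satisfying (a) and the following two conditions.

(b$_v$) Statement (b) holds for the pairs whose common value lies in $\{c_1,\dots,c_v\}$.

(c$_v$) For each $\alpha\in\mathcal A$ and each $p\in M$ with $\varphi(p)\in\{c_{v+1},\dots,c_m\}$, there is a circle measure $\nu_{\alpha,p}$ at $\alpha(p)$ with $\int|F-\varphi(p)|\,d\nu_{\alpha,p}<\varepsilon\delta$.

*The case $v=0$.* Translate the discs to have centres $3,6,9,\dots$, and join consecutive discs by real segments. Extend $\varphi$ over the segments by paths in $Y$. By Mergelyan's theorem, a polynomial map $q$ approximates the extension to within $\min(\varepsilon,\varepsilon\delta)$, and closely enough to have values in $Y$. A small neighbourhood $U$ of the discs and segments can be chosen simply connected and symmetric about $\mathbb R$, with $q(U)\subset Y$.

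For the ball, take a conformal map $R:\mathbb D\to U$ and put
$$b(z)=R(z_1),\qquad\alpha(x)=(R^{-1}(x),0).$$
For the bidisc, take a conformal map $R:\{|\operatorname{Im}\zeta|<\pi\}\to U$ that is real on $\mathbb R$. In the coordinates $w$, put
$$b(w)=R(\log w_1-\log w_2),\qquad\alpha(x)=(e^{\zeta/2},e^{-\zeta/2}),\quad\zeta=R^{-1}(x).$$

In both cases $b\circ\alpha=\mathrm{id}$. For $p\in M$, the set $\{b=p\}$ is a slice through $\alpha(p)$. In the bidisc it is $\{w_1=e^\zeta w_2\}$ with $\zeta$ real. Moreover, $b$ extends continuously to all but at most two boundary points of this slice. So $F(z)=q(b(\rho z))$ and $\mathcal A=\{\alpha\}$ satisfy (a) and (c$_0$) when $\rho<1$ is close to $1$. Condition (b$_0$) is vacuous.

*From $v-1$ to $v$.* The inequalities in (c$_{v-1}$) are strict. Precomposing the defining automorphisms with small rotations about $o$, we may therefore assume that the measures $\nu_{\alpha,p}$ belong to distinct slices. Let $\lambda$ be the sum of volume measure on $\Omega$ and the $\nu_{\alpha,p}$ with $\varphi(p)\in\{c_{v+1},\dots,c_m\}$.

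Apply Lemma 1, with $c=c_v$, to all the $\nu_{\alpha,p}$ with $\varphi(p)=c_v$. This gives $F'$, $V$ and $P$. Lemma 2 then gives $F''$, $V'$ and $u$. Apply Lemma 3 to $F''\circ u$, $u^{-1}V'$, $u^{-1}P$ and $(u^{-1})_*\lambda$, and replace each resulting $\gamma$ by $\gamma u^{-1}$. We obtain $\widetilde F\in A(\Omega,Y)$ and a finite family $\mathcal G$ such that:

- all the norms $\|\widetilde F\circ\gamma-F\|_\lambda$ are less than a positive number prescribed in advance;
- for each $h\in\mathcal H$, some $h(\gamma P)$ lies in a closed ball of radius $\varepsilon$.

Take $\widetilde F$ and $\{\gamma\circ\alpha:\gamma\in\mathcal G,\ \alpha\in\mathcal A\}$ as the new data.

Since $\lambda$ dominates volume measure, $\widetilde F\circ\gamma-F$ is uniformly small on the compact set $\bigcup_\alpha\alpha(X)$. So (a) persists. Condition (c$_v$) holds with the measures $\gamma_*\nu_{\alpha,p}$.

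Given $h$, first choose $\gamma$ so that $h(\gamma P)$ lies in a closed ball of radius $\varepsilon$. By (1), applied to $h\circ\gamma$, the values $h(\gamma\alpha p)$ with $\varphi(p)=c_v$ lie in the concentric closed ball of radius $5\varepsilon$. This holds for *every* $\alpha\in\mathcal A$. Now choose $\alpha$ by applying (b$_{v-1}$) to $h\circ\gamma$. Then $\gamma\circ\alpha$ satisfies (b$_v$). ∎

## 5. Passing to the limit

In this section either $D$ satisfies (i) of Theorem A and $\Omega=\mathbb B$, or $D=\Omega=\mathbb D^2$.

**Lemma 5.** *There are a peak point $\zeta\in\partial D$ for $A(D)$ and a point $e\in\overline\Omega$ with the following property. For each $\varepsilon>0$ and each neighbourhood $U$ of $\zeta$, there are a map $s:\overline D\to\overline\Omega$ with components in $A(D)$, and a holomorphic map $t:\Omega\to D\cap U$ with image relatively compact in $D$, such that*
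$$|s-e|<\varepsilon\ \text{ off }U,\qquad|s\circ t-\mathrm{id}|<\varepsilon\ \text{ on }\Omega.$$

*Proof.* For the bidisc take $\zeta=(-1,-1)$ and $e=o$. Put
$$s_0(z)=z\prod_{k=1,2}\frac{1-z_k}{1+\tau-z_k},\qquad s=s_0\circ T_r^{-1},\qquad t(z)=T_r(\rho z).$$
The map $s_0$ vanishes at infinity. It suffices to choose $\rho<1$ close to $1$, then $\tau>0$ small, then $r>0$ small.

In case (i), choose affine coordinates so that the point of contact is $\zeta=0$ and $\operatorname{Re}z_1\ge|z|^2$ on $\overline D$. Then $e^{-z_1}$ peaks at $0$. Near $0$,
$$D=\{\operatorname{Re}z_1>R(z)+o(|z|^2)\},$$
where $R$ is a positive definite real quadratic form in $(\operatorname{Im}z_1,z_2,\dots,z_n)$.

Write $R=\operatorname{Re}Q+H$, where $Q$ is a holomorphic quadratic form and $H(z)=\frac12(R(z)+R(iz))$ is Hermitian and positive definite. Choose $v$ on the $z_2$-axis with $H(v)=1$. The linear function $\ell(z)=H(z,v)$ satisfies $\ell(v)=1$ and $|\ell|^2\le H$.

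Given $\eta>0$, near $0$ in $\overline D$ we have $\operatorname{Re}(z_1-Q)\ge|\ell|^2-\eta|z|^2$. Since $\operatorname{Re}z_1\ge0$, it follows that there
$$\operatorname{Re}(z_1-xQ)-|x\ell|^2\ge-\eta|z|^2\qquad(0\le x\le1).$$
For $x=0$ this inequality holds on all of $\overline D$.

Take $b=\psi(e^{-mz_1})$, with $\psi$ thin and $m$ large. We can arrange that $b$ is within $\eta$ of $[0,1]$ everywhere, and within $\eta$ of $0$ outside the neighbourhood just used. Then
$$\operatorname{Re}(z_1-bQ)-|b\ell|^2\ge-C\eta|z|^2\quad\text{on }\overline D,$$
with $C$ independent of $\eta$. So, given $\mu>0$, we can choose $b$ such that $\sigma=((1+\mu)z_1-bQ,\ b\ell)$ satisfies
$$\operatorname{Re}\sigma_1-|\sigma_2|^2\ge\tfrac\mu2|z|^2.$$

In the coordinates $w$ of $\mathbb B$, define
$$s=(\tau^{-2}\sigma_1,\tau^{-1}\sigma_2),\qquad t_0(w)=\tau^2\big(w_1+Q(v)w_2^2,0,\dots,0\big)+\tau w_2v .$$
Then $s$ maps $\overline D$ into $\overline{\mathbb B}$. As $\tau\to0$, it tends uniformly off $U$ to the point $e$ at infinity.

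Uniformly for $w$ in a compact subset of $\mathbb B$, the point $z=t_0(w)$ satisfies
$$\operatorname{Re}z_1-R(z)=\tau^2(\operatorname{Re}w_1-|w_2|^2)+O(\tau^3).$$
So it lies in $D\cap U$ for small $\tau$. Since $b(0)=1$, we also have
$$s(t_0(w))\to w+\mu\,(w_1+Q(v)w_2^2,\,0).$$
Let $t$ be the dilation $z\mapsto\rho z$ of $\mathbb B$ followed by $t_0$. Choosing $\rho$, $\mu$, $b$, $\tau$ in this order proves the lemma. ∎

**Lemma 6.** *For every sequence $F_k\in A(\Omega,Y)$ there are holomorphic maps $F:D\to Y$ and $t_k:\Omega\to D$ with $|F\circ t_k-F_k|<1/k$.*

*Proof.* Suppose $G\in A(D,Y)$ and $k$ are given. Let $g$ peak at $\zeta$, and let $q:[0,1]\to Y$ be a polynomial path from $G(\zeta)$ to $F_k(e)$. For a thin cutoff $\psi$ and large $m$, the map
$$G_1=G+q(\psi(g^m))-q(0)$$
lies in $A(D,Y)$: near $\zeta$ it is close to the path, and elsewhere it is close to $G$. Also $G_1(\zeta)=F_k(e)$.

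Take $s$ and $t=t_k$ from Lemma 5, with $U$ and $\varepsilon$ small, and put
$$G_2=G_1+F_k\circ s-F_k(e).$$
This map is close to $F_k\circ s$ on $U$ and close to $G_1$ off $U$. Thus $G_2\in A(D,Y)$. Moreover, $G_2\circ t_k$ is as close to $F_k$ as we wish, and $G_2$ is as close to $G$ as we wish on any given compact subset of $D$.

Start with a constant map and perform this step for $k=1,2,\dots$. Use compact sets that exhaust $D$ and contain the images of the earlier $t_j$. If the errors decrease fast enough, the maps converge locally uniformly, and the limit has values in $Y$ and satisfies all the inequalities. ∎

**Proposition 7.** *Let $\varphi_j:\mathbb D\to Y$, $j\ge1$, be holomorphic. Let $M\subset\mathbb D$ be countable, and real if $\Omega=\mathbb D^2$. There are a holomorphic map $F:D\to Y$ and contractive unital homomorphisms $\Pi_j:H^\infty(D)\to H^\infty(\mathbb D)$ such that $\Pi_j(g\circ F)=g\circ\varphi_j$ for $g\in H^\infty(Y)$, and*
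$$(\Pi_jh)(p)=(\Pi_lh)(q)\quad\text{whenever }p,q\in M\text{ and }\varphi_j(p)=\varphi_l(q).\tag{7}$$

*Proof.* For $k\ge2$ apply Proposition 4, with $\varepsilon=1/k$, to $\varphi_1,\dots,\varphi_k$ on the closed disc of radius $1-1/k$. On each disc mark those of the first $k$ points of $M$ that are interior. This gives $F_k$ and $\mathcal A_k$. Lemma 6 then gives $F$ and $t_k$.

Let $S$ be a subset of the unit ball of $H^\infty(D)$ with exactly $k$ elements. Choose $\alpha\in\mathcal A_k$ by Proposition 4(b) for the map $k^{-1/2}(h\circ t_k)_{h\in S}\in\mathcal H$. Let $\alpha_{S,j}$ be the restriction of $t_k\circ\alpha$ to the $j$th disc. Then
$$|F\circ\alpha_{S,j}-\varphi_j|<\frac2k,\qquad|h(\alpha_{S,j}(p))-h(\alpha_{S,l}(q))|\le\frac{10}{\sqrt k}$$
for $j,l\le k$, $h\in S$, and marked points with $\varphi_j(p)=\varphi_l(q)$.

The finite sets $S$ are directed by inclusion. Fix an ultrafilter containing all tails of this directed set, and define
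$$\Pi_jh=\lim_Sh\circ\alpha_{S,j}.$$
The limit exists locally uniformly on $\mathbb D$ by Montel's theorem. It is linear, multiplicative, unital and contractive in $h$. The two estimates give the remaining assertions. ∎

## 6. Proof of Theorem A

**Case (i).** Apply Proposition 7 to all affine discs $\varphi_j(\zeta)=y+\zeta v$ contained in $Y$ with $y,v\in\mathbb Q[i]^N$. Take $M=\mathbb D\cap\mathbb Q[i]$. For $h\in H^\infty(D)$, (7) shows that
$$\hat h(\varphi_j(p))=(\Pi_jh)(p),\qquad p\in M,$$
defines a function $\hat h$ on $Y\cap\mathbb Q[i]^N$, bounded by $\|h\|_\infty$.

This function is locally Lipschitz. To see this, let $y,y'$ be distinct rational points of a ball of radius $r$ whose concentric ball of radius $5r$ lies in $Y$. Write $y'=y+pv$ with $p$ and $v$ rational and $3r<|v|<4r$. The Schwarz lemma gives
$$|\hat h(y')-\hat h(y)|\le2\|h\|_\infty|p|\le\frac{2\|h\|_\infty}{3r}|y'-y|.$$

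Let $\Pi h$ be the continuous extension of $\hat h$ to $Y$. By continuity, $(\Pi h)\circ\varphi_j=\Pi_jh$. By uniform approximation, $\Pi h$ is then holomorphic on every small affine disc, and hence on $Y$.

The map $\Pi$ is a contractive unital homomorphism with $\Pi(g\circ F)=g$, because these properties hold at the rational points.

**Case (ii).** We first prove the conclusion for $D=\mathbb D^2$ and the convex target
$$\mathcal T=\{x+iy:x,y\in\mathbb R^2,\ |y|<1\}.$$
Identify $\mathbb D$ conformally with the strip $\Sigma=\{|\operatorname{Im}\zeta|<1\}$, so that $(-1,1)$ corresponds to $\mathbb R$. Apply Proposition 7 to the maps $\zeta\mapsto x+\zeta v$ with $x,v\in\mathbb Q^2$ and $|v|<1$. Take $M=\mathbb Q$.

As before, each $h$ defines a function $\hat h$ on $\mathbb Q^2$. It is Lipschitz, since $|(\Pi_jh)'|\le\|h\|_\infty$ on $\mathbb R$. So it extends continuously to $\mathbb R^2$.

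By Montel's theorem, for all $x,v\in\mathbb R^2$ with $|v|<1$, the function $\zeta\mapsto\hat h(x+\zeta v)$ extends from $\mathbb R$ to a holomorphic function $h_{x,v}$ on $\Sigma$, bounded by $\|h\|_\infty$. By uniqueness of the extension, it depends continuously on $x$.

Let $G_\tau$ be the Gaussian approximate identity on $\mathbb R^2$. The convolution $\hat h*G_\tau$ extends to an entire function on $\mathbb C^2$, and
$$(\hat h*G_\tau)(x+\zeta v)=\int h_{x-x',v}(\zeta)\,G_\tau(x')\,dx'.$$
This holds for real $\zeta$, and therefore for all $\zeta\in\Sigma$. Every point of $\mathcal T$ has the form $x+\zeta v$, so $|\hat h*G_\tau|\le\|h\|_\infty$ on $\mathcal T$.

A normal limit as $\tau\to0$ gives $\Pi h\in H^\infty(\mathcal T)$ equal to $\hat h$ on $\mathbb R^2$. Holomorphic functions on $\mathcal T$ are determined by their values on $\mathbb Q^2$, so $\Pi$ has the required properties.

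Next, $\mathcal T$ is biholomorphic to a domain satisfying (i). Consider the automorphism of $\mathbb C^2$ given by
$$w_1=2(1+iz_1)+\tfrac12z_2^2,\qquad w_2=z_2/\sqrt2 .$$
For $z=x+iy$ it satisfies
$$\operatorname{Re}w_1-|w_2|^2=(1-y_1)^2+1-|y|^2.$$
So it maps $\mathcal T$ into $\mathbb B$, written in the coordinates $w$. It sends the smooth boundary point $(i,0)$ to the point $w=0$ of the sphere. Case (i) therefore applies to $\mathcal T$.

Finally, the conclusion of the theorem is transitive. If $(F_1,\Pi_1)$ works for $(D,D')$ and $(F_2,\Pi_2)$ works for $(D',Y)$, then $(F_2\circ F_1,\Pi_2\circ\Pi_1)$ works for $(D,Y)$. The conclusion holds for $(\mathbb D^n,\mathbb D^2)$ by projection and restriction. We have proved it for $(\mathbb D^2,\mathcal T)$, and for $(\mathcal T,Y)$ whenever $Y$ is simply connected. ∎

## 7. Proof of Corollary B

**1.** The shell $Y=\{y\in\mathbb C^2:\delta<|y|^2<1\}$ is simply connected. Let $F=(f_1,f_2)$ and $\Pi$ be given by Theorem A. A bounded solution of $f_1g_1+f_2g_2=1$ would give
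$$y_1\,\Pi g_1+y_2\,\Pi g_2=1\quad\text{on }Y.$$
By Hartogs' theorem, $\Pi g_1$ and $\Pi g_2$ extend holomorphically to the ball, and the identity persists there. At $y=0$ it is false.

**2.** We use the Brouwer argument, as in [12]. Let $Y$ be the ball of radius $2$ in $\mathbb C^{2m}$, and write $F=(f_1,\dots,f_{2m})$. The tuple
$$\Big(f_1,\dots,f_m,\ 1-\sum_{j=1}^mf_jf_{m+j}\Big)$$
is unimodular. Suppose it is reducible. Apply $\Pi$ and restrict to the points $(y,\bar y)$ with $|y|\le1$. We obtain a continuous zero-free map
$$y\mapsto y+(1-|y|^2)\,a(y)$$
from the closed unit ball of $\mathbb C^m$ to $\mathbb C^m$. It is the identity on the sphere, contradicting the no-retraction theorem. So both ranks exceed $m$, for every $m$.

**3.** If $Y$ is a ball, the map sending $y$ to the character $h\mapsto(\Pi h)(y)$ is continuous and injective. So the maximal ideal space contains homeomorphic copies of closed balls of every dimension.

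**4.** Let $Y\subset\mathbb C^6$ be a tubular neighbourhood of the sphere $S^5=\{(y,\bar y):y\in\mathbb C^3,\ |y|=1\}$, so small that $|\sum_{j\le3}y_jy_{3+j}-1|<\frac12$ on $Y$. It is simply connected, and the first three components of $F$ form a unimodular triple.

Suppose this triple is the first row of an invertible matrix. Applying $\Pi$, restricting to $S^5$ and using Gram–Schmidt gives a section of the principal bundle $U(3)\to S^5$. Then $U(3)$ is homeomorphic to $S^5\times U(2)$. This is impossible, since $\pi_4(U(3))=0$ and $\pi_4(U(2))=\mathbb Z/2$.

**The isomorphism.** Let $E=H^\infty(\mathbb D^m)$ and $E'=H^\infty(\mathbb D^n)$ with $m,n\ge2$. By Theorem A, each is isometric to a complemented subspace of the other. The decomposition
$$f(z)=f_0(z_1^2,z_2,\dots)+z_1f_1(z_1^2,z_2,\dots)$$
shows that each is isomorphic to its own square. Pełczyński's decomposition argument now gives $E\cong E\oplus E'\cong E'$. ∎
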